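\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathscr T}
\newcommand{\ML}{\mathscr{ML}}
\newcommand{\G}{\mathscr G}
\newcommand{\I}{\mathscr I}
\newcommand{\B}{\mathscr B}
\newcommand{\W}{\mathcal W}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rmin}{\widetilde{\min}}

\title{Rigidity of anti-de Sitter (2+1)-spacetimes with particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
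We prove that a convex maximal globally hyperbolic anti-de Sitter (2+1)-spacetime with particles of angles less than $\pi$ is determined by the two metrics on the boundary of its convex core and, if it is not Fuchsian, by the two bending laminations. All the expected data occur. This settles both conjectures of Mess in the presence of particles. For all cone angles less than $2\pi$, we prove that anti-de Sitter spacetimes and hyperbolic cone-manifolds with strictly convex boundary are infinitesimally rigid relative to the boundary metric. These results come from a single $L^2$ estimate on convex projective 3-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Motivation}

Closed convex surfaces in Euclidean space are determined by their intrinsic metrics. This principle survives changes of both geometry and topology. Compact hyperbolic 3-manifolds with smooth strictly convex boundary are determined by the boundary metric~\cite{Sch}, and so are globally hyperbolic compact anti-de Sitter (AdS) (2+1)-spacetimes. The AdS statement was proved near the Fuchsian locus by Prosanov--Schlenker~\cite{PS}, and then in general by Prosanov--Schlenker--Smith~\cite{PSS}.

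Those spacetimes are empty. In (2+1)-gravity, matter is modelled by \emph{particles}: cone singularities along timelike geodesics, with angle deficit proportional to the mass. Do boundary data still determine a spacetime that contains matter? The proofs just quoted transfer the problem to a flat space by the Pogorelov map, and for this the universal cover has to be a subset of the model space. A particle of generic angle rules this out. In this paper we replace the Pogorelov map by an $L^2$ estimate. It does not see the signature of the metric, and it tolerates all cone angles less than $2\pi$.

\subsection{Parallels between spacetimes with and without particles}

Fix a closed oriented surface $S$ of genus $k\geq2$, points $p_1,\dots,p_n\in S$ with $n\geq 1$, and angles $\theta_1,\dots,\theta_n\in(0,\pi)$. Put $S^\circ=S\setminus\{p_i\}$. Let $\T$ be the Teichm\"uller space of hyperbolic metrics on $S$ with these cone angles, and let $\ML$ be the space of compactly supported measured laminations on $S^\circ$. Two laminations $\lambda,\mu$ \emph{fill} if $i(\alpha,\lambda)+i(\alpha,\mu)>0$ for every nonzero $\alpha\in\ML$.

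Let $\G$ be the space of isotopy classes of maximal globally hyperbolic AdS structures on $S\times\R$ with particles of angle $\theta_i$ along $\{p_i\}\times\R$ that are \emph{convex}, i.e., contain a convex Cauchy surface orthogonal to the particles. Bonsante--Schlenker~\cite{BS09} extended the theory of Mess~\cite{Mes} to this setting. A spacetime $N\in\G$ has left and right metrics, which identify $\G$ with $\T\times\T$. It is \emph{Fuchsian} if they coincide, and $\G^*$ denotes the set of non-Fuchsian spacetimes. The spacetime also has a convex core. The future and past boundaries of the core carry metrics $m_\pm\in\T$ and bending laminations $l_\pm\in\ML$. This gives two maps
\[
\I=(m_+,m_-):\G\to\T\times\T,\qquad \B=(l_+,l_-):\G^*\to\ML\times\ML .
\]
Mess conjectured that, without particles, each of these pairs determines the spacetime.

\begin{question}\label{q1}
Are $\I$ and $\B$ injective, and what are their images?
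\end{question}

We refer to~\cite{BBD} for the conjectures of Mess and for a list of problems on particles.

\subsection{Manifolds with boundary}

For smooth boundaries, the central issue raised in~\cite{PS} is infinitesimal rigidity. It makes sense for all cone angles, and in hyperbolic geometry as well.

\begin{question}\label{q2}
Let $M$ be a compact hyperbolic or globally hyperbolic AdS cone-manifold with strictly convex boundary. Is a first-order deformation that preserves the cone angles and the boundary metric necessarily trivial?
\end{question}

\subsection{Our results}

We answer Question~\ref{q1} completely.

\begin{thm}\label{thI}
The map $\I:\G\to\T\times\T$ is a homeomorphism.
\end{thm}

\begin{thm}\label{thB}
The map $\B$ is a homeomorphism from $\G^*$ onto the set of filling pairs.
\end{thm}

Let $E_\lambda:\T\to\T$ be the left earthquake along $\lambda$. The proof of Theorem~\ref{thB} also gives

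\begin{crl}\label{crE}
If $\lambda$ and $\mu$ fill, then $E_\mu\circ E_\lambda$ has exactly one fixed point in $\T$, and $1$ is not an eigenvalue of its differential there.
\end{crl}

Our answer to Question~\ref{q2} covers every particle of positive mass. Precise definitions are given in Sections~\ref{scone} and~\ref{sinf}.

\begin{thm}\label{thInf}
Let $M$ be one of the following, with all cone angles in $(0,2\pi)$:
\begin{enumerate}
\item[(a)] a globally hyperbolic AdS spacetime $S\times[-1,1]$ with particles $\{p_i\}\times[-1,1]$ and strictly convex spacelike boundary;
\item[(b)] a compact connected hyperbolic 3-manifold, singular along disjoint closed geodesics and arcs, with strictly convex (possibly empty) boundary.
\end{enumerate}
Then every first-order deformation of $M$ that preserves the cone angles and the induced metric on $\pt M$ is trivial.
\end{thm}

The proofs do not use $n\geq1$, but our subject is the singular case. We do not prove a global counterpart of Theorem~\ref{thInf} for smooth boundaries.

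\subsection{A word on the proofs}

A first-order deformation is a closed 1-form with values in the flat bundle of Killing fields. This bundle is $\Lambda^2E^*$, where $E$ is the rank 4 bundle of the underlying projective structure. Convexity provides a complete Hessian metric on the cone over the interior of $M$, hence a K\"ahler metric on the tangent bundle of that cone. Deformations that preserve the boundary metric turn out to be square integrable. The K\"ahler identities then give a spectral gap with a universal constant (Theorem~\ref{thL2}), and Theorem~\ref{thInf} follows.

The same estimate applies to convex cores bent along closed curves. Its constant does not depend on the boundary, so the conclusion passes to limits, and a connectedness argument extends it to all of $\G^*$. Two length estimates then turn infinitesimal rigidity into Theorems~\ref{thI} and~\ref{thB}.

\subsection{Related results}

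Without particles, existence is due to Diallo~\cite[Appendix]{BDMS} in Theorem~\ref{thI} and to Bonsante--Schlenker~\cite{BS12} in Theorem~\ref{thB}. The latter paper also discusses cone singularities. Uniqueness in Theorem~\ref{thB} without particles is proved in~\cite{PSS}. Angles of the form $2\pi/j$ can be removed by passing to a finite cover. For other angles we know of no earlier global uniqueness statement. The analogous conjectures of Thurston for nonsingular hyperbolic manifolds were proved by Dular--Schlenker~\cite{DS1,DS2}.

Without singularities, Theorem~\ref{thInf} is due to~\cite{PSS} in case (a) and to~\cite{Sch} in case (b). Without boundary, it is the theorem of Hodgson--Kerckhoff~\cite{HK}. Hyperbolic cone-manifolds with prescribed conformal structure at infinity or bending lamination are studied in~\cite{Bro,MS,LS}.

Several of our tools have predecessors. Vanishing theorems on Hessian manifolds go back to Koszul and Shima~\cite{Kos,Shi}. Obtaining a spectral gap from a bounded primitive of the K\"ahler form is an idea of Donnelly--Fefferman and Gromov~\cite{DF,Gro}. The two inequalities of Lemma~\ref{length} are versions with particles of estimates in~\cite{Bel} and~\cite{BS12}. Lemma~\ref{vary} is a substitute for Bonahon's differentiability theorem~\cite{Bon}, and the quadratic form used to obtain it appears in~\cite{BF}.

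\medskip
\textbf{Notations.}
\begin{center}
\begin{tabular}{|c|l|}
\hline
$M^\circ$, $\hat M$ & the regular part of a cone-manifold $M$; the cone over $M$\\ \hline
$E$ & the flat rank 4 bundle over $M^\circ$\\ \hline
$\varphi$, $G$ & a potential on $\hat M$ and its Hessian\\ \hline
$\T$, $\ML$ & cone-metrics on $S$; measured laminations on $S^\circ$\\ \hline
$\G$, $\G^*$ & convex maximal spacetimes; the non-Fuchsian ones\\ \hline
$\ell_\lambda$, $e_\lambda$, $E_\lambda$ & length function, earthquake vector field, earthquake\\ \hline
$L_\pm$ & first-order deformations with $l_\pm$ fixed\\ \hline
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Projective cone-manifolds}\label{scone}

Let $C_\theta$ be the Euclidean cone of angle $\theta$, with multivalued coordinate $w=re^{i\vartheta}$, $\vartheta\in\R/\theta\mathbb Z$. A \emph{projective cone-manifold} is a 3-manifold $M$ together with a principal $\R_+$-bundle $\hat M\to M$ and an atlas of $\R_+$-equivariant charts of $\hat M$. The charts take values in $\R^4$ or in $C_\theta\times\R^2$, and we write $y$ for the coordinate in $\R^2$. Transition maps are linear of determinant $\pm1$. Near $\{w=0\}$ they are products of a similarity of $C_\theta$ and a linear map of $\R^2$.

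The set $\{w=0\}$ is the \emph{singular locus}, and $M^\circ$ is its complement in $M$. The tangent bundle of $\hat M$ descends to a flat bundle $E$ over $M^\circ$. Partial derivatives $\pt$, Hessians $D^2$, the measure $dx$ and the local Sobolev spaces $W^{1,2}$ always refer to linear coordinates.

A hyperbolic cone-manifold or an AdS spacetime with particles $(M,g)$ is an example, with $\hat M=M\times\R_+$ and the flat metric $-dR^2+R^2g$. Its bundle of Killing fields is $\Lambda^2E^*$. A function $f$ on $M$ extends to the 1-homogeneous function $Rf$, and then
\[
D^2f=\Hess f-fg \quad\text{on } TM .
\]
We call $f$ \emph{strictly concave} if this form is negative definite, also in the limit at singular points. If moreover $f>0$, then $G_f:=D^2(-\log f)$ is positive definite on $\hat M$.

Let $f$ be smooth off the singular locus. It is \emph{radial} if near the singular locus it is a smooth function of $(|w|^2,y)$. It is \emph{tame} if there $f=f_0+f_1$, with $f_0$ radial and $\pt^jf_1=o(r^{2-j})$ locally uniformly for $j\leq2$. A tame function can be made radial by a change that is arbitrarily small in the fine $C^2$ topology. Indeed, subtract $\zeta(y)\chi(r/\varepsilon)f_1$, where $\zeta,\chi$ are cut-off functions and $\varepsilon$ is small, and repeat this over a locally finite cover of the singular locus.

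The boundary of $M$ is \emph{strictly convex} if it is transverse to the singular locus and has a tame defining function $\varrho$, positive inside, with $D^2\varrho$ negative definite on $T\pt M$. At singular points this means that $\pt M$ is orthogonal to the singular line and that its shape operator tends to a positive multiple of the identity.

We write $\rmin(X,Y)$ for a smooth, concave, nondecreasing, 1-homogeneous function of $X,Y>0$ that equals $\min(X,Y)$ unless $X/Y$ is close to 1.

\subsection{Earthquakes on cone surfaces}\label{squake}

The spaces $\T$ and $\ML$ are homeomorphic to $\R^{6k-6+2n}$, and weighted simple closed curves are dense in $\ML$. We use the following standard facts.
\begin{enumerate}
\item[(E1)] The length function $\ell_\lambda$ is smooth and depends continuously on $\lambda$ in the $C^\infty_{\rm loc}$ topology. Its Hamiltonian vector field $e_\lambda$ for Goldman's symplectic form generates the earthquake flow $E_{t\lambda}$, $t\in\R$.
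\item[(E2)] If $\lambda,\lambda'$ are closed geodesics with weights $a,a'$, crossing at angles $\alpha_p$, then $d\ell_{\lambda'}(e_\lambda)=aa'\sum_p\cos\alpha_p$. In general $|d\ell_{\lambda'}(e_\lambda)|\leq i(\lambda,\lambda')$. The function $\ell_{\lambda'}$ is convex along the orbits of $e_\lambda$, strictly so if $i(\lambda,\lambda')>0$.
\item[(E3)] If $\lambda,\mu$ fill, then $\ell_\lambda+\ell_\mu$ is proper.
\item[(E4)] For $h,h'\in\T$ there is a unique $\lambda\in\ML$ with $E_\lambda h=h'$.
\end{enumerate}
Fact (E4) is the earthquake theorem of~\cite{BS09}. Facts (E1)--(E3) are due to Kerckhoff, Wolpert and Goldman~\cite{Ker1,Ker2,Wol,Gol}. They hold with the same proofs for cone angles less than $\pi$, because simple geodesics keep a definite distance from the cone points; see~\cite{BS09,BS12}.

\subsection{Spacetimes with particles}\label{sspace}

Let $N\in\G$ have left and right metrics $h_l,h_r$. By~\cite{BS09}, the holonomy of $N^\circ$ is the pair of holonomies of $h_l,h_r$. The convex core $C$ is the smallest nonempty closed convex subset of $N$. Its boundary components $\pt_\pm C$ are pleated Cauchy surfaces orthogonal to the particles, and
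\begin{equation}\label{mess}
h_l=E_{l_+}m_+=E_{-l_-}m_-,\qquad h_r=E_{-l_+}m_+=E_{l_-}m_- .
\end{equation}
By (E4) and invariance of domain, each of the maps $N\mapsto(m_\pm,l_\pm)$ is a homeomorphism $\G\to\T\times\ML$. If the two boundary components touch, then by convexity they coincide and $N$ is Fuchsian. So $C\cong S\times[-1,1]$ for $N\in\G^*$. The set $\G^*$ is connected.

By Chen--Schlenker~\cite{CS}, $N\setminus C$ is foliated by strictly convex surfaces of constant Gauss curvature, orthogonal to the particles and umbilic on them. Thus $C$ lies in the interior of a compact subset as in Theorem~\ref{thInf}(a).

We call $N\in\G^*$ \emph{rational} if both $l_\pm$ are weighted multicurves. If $l_-=\sum a_j\gamma_j$, the future of $\pt_-C$ has the following standard description~\cite{Mes,BB,BS09}. Replace each $\gamma_j\subset\pt_-C$ by an annulus $\gamma_j\times[0,a_j]$ with second coordinate $\beta$, and put $d\beta=0$ elsewhere. Let $m$ be the pull-back of $m_-$ by the map collapsing the annuli. Then the future of $\pt_-C$ is $S\times(0,\pi/2)$ with the metric
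\begin{equation}\label{cosmo}
-d\tau^2+\cos^2\tau\; m+\sin^2\tau\; d\beta^2 .
\end{equation}
The level sets of $\beta$ over the annuli are totally geodesic. We call them \emph{walls}.

\subsection{Reminder on cohomology}\label{scoh}

The tangent space $T_N\G=T_{h_l}\T\oplus T_{h_r}\T$ is the subspace of $H^1(S^\circ;\Lambda^2E^*)$ of classes that vanish on the meridians. These are the classes that have compactly supported representatives. For $N\in\G^*$ put
\begin{align*}
L_+&=\{(dE_{l_+}v,\,dE_{-l_+}v): v\in T_{m_+}\T\},\\
L_-&=\{(dE_{-l_-}v,\,dE_{l_-}v): v\in T_{m_-}\T\}.
\end{align*}
These subspaces depend continuously on $N$.

Let $P=(\id,-\id)$ be the involution of $\Lambda^2E^*=\mathfrak{sl}_2\R\oplus\mathfrak{sl}_2\R$. Up to sign it is the Hodge star. Hence it sends the stabilizer of a spacelike plane $\{X=0\}$ onto $X\wedge E^*$. It sends translations along a geodesic $\{X=Y=0\}$ to multiples of $X\wedge Y$.

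\begin{lm}\label{exact}
Near a singular point of angle $\theta<2\pi$, a closed square integrable $\Lambda^2E^*$-valued 1-form is the differential of a section of class $W^{1,2}$.
\end{lm}

\begin{proof}
The only obstruction to exactness is the period, along the circles $r=\mathrm{const}$, of the component fixed by the rotation. It does not depend on the circle. If it were nonzero, the squared $L^2$ norm would be at least a multiple of $\int_0dr/r$. A primitive is square integrable by the Poincar\'e inequality on sectors.
\end{proof}

\section{An $L^2$ estimate}

In this section $M$ is a projective cone-manifold without boundary, with all cone angles less than $2\pi$. A \emph{potential} is a radial function $\varphi$ on $\hat M$ such that $\varphi(tx)=\varphi(x)-\log t$ and $G=D^2\varphi$ is positive definite everywhere. It is \emph{complete} if there is a proper tame function $b:M\to[0,\infty)$ with $|db|_G$ bounded.

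For a $\Lambda^2E^*$-valued form $\omega$ on $M^\circ$, the density $|\omega|_G^2\det G\,dx$ on $\hat M$ is invariant under dilations. We let $\|\omega\|^2$ be its integral over $\hat M/2^{\mathbb Z}$. Over compact subsets of $M$ this is equivalent to the usual $L^2$ norm.

\begin{thm}\label{thL2}
Let $\varphi$ be a complete potential. Let $\omega$ be a smooth $\Lambda^2E^*$-valued 1-form on $M^\circ$ such that $\|\omega\|<\infty$ and $d\omega$ has compact support in $M^\circ$. Then there is a smooth section $\sigma$ of $\Lambda^2E^*$ with $\|\sigma\|<\infty$ and
\[
\|\omega-d\sigma\|\leq\sqrt2\,\|d\omega\| .
\]
\end{thm}

\subsection{K\"ahler identities}

Let $\Omega^{p,q}$ be the space of forms
\[
u=\sum_{|I|=p,\,|J|=q}u_{IJ}(x)\,dz^I\wedge d\bar z^J
\]
over the regular part of $\hat M$ whose coefficients are real, smooth and homogeneous of degree $2-p-q$. A $\Lambda^2E^*$-valued $q$-form on $M^\circ$ is an element of $\Omega^{2,q}$. Put
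\[
d'=\sum dz^j\wedge\pt_j,\qquad d''=\sum d\bar z^j\wedge\pt_j,\qquad \iota=\sum x^j\,\iota_{\pt/\pt z^j}.
\]
On $\Lambda^2E^*$-valued forms, $d''$ is the flat differential $d$. Define norms by $\la dz^i,dz^j\ra=\la d\bar z^i,d\bar z^j\ra=G^{ij}$. In every bidegree $|u|^2_G$ is homogeneous of degree 4, and $\det G\,dx$ is homogeneous of degree $-4$. So $\|u\|$ is defined as above. Let $\delta',\delta''$ be the formal adjoints of $d',d''$.

The tangent bundle of the regular part of $\hat M$ has complex coordinates $z=x+ix'$. The metric $G_{ij}dz^id\bar z^j$ on it is K\"ahler, with volume $\det G\,dx\,dx'$. Up to constant factors, $d',d''$ are $\pt,\bar\pt$ acting on forms independent of $x'$. Likewise $\delta',\delta''$ are their K\"ahler adjoints: the divergence terms in the integration by parts are dilation invariant, so they integrate to zero on $\hat M/2^{\mathbb Z}$. Hence
\begin{equation}\label{kahler}
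\begin{gathered}
\Delta:=d'\delta'+\delta'd'=d''\delta''+\delta''d'',\\
d''\delta'=-\delta'd'',\qquad d'\delta''=-\delta''d',\qquad \delta'\delta''=-\delta''\delta' .
\end{gathered}
\end{equation}
Euler's formula gives $G(x,x)=1$, and therefore
\begin{equation}\label{euler}
|\iota u|\leq|u|,\qquad d'\iota+\iota d'=2-q\quad\text{on }\Omega^{p,q}.
\end{equation}

Let $\W$ be the space of forms of class $W^{1,2}$ with compact support in $M$. The singular locus has codimension 2, hence zero capacity. So smooth forms with compact support in $M^\circ$ are dense in $\W$, and we may integrate by parts against elements of $\W$. In particular, put
\[
Q(u,v)=\la d'u,d'v\ra+\la\delta'u,\delta'v\ra-\la d''u,d''v\ra-\la\delta''u,\delta''v\ra .
\]
Then~\eqref{kahler} implies
\begin{equation}\label{Q}
Q(u,v)=0\quad\text{if } v\in\W \text{ and } d'u,\delta'u,d''u,\delta''u\in L^2_{\rm loc}.
\end{equation}
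For $\sigma\in\Omega^{2,0}\cap\W$, equations~\eqref{euler} and~\eqref{Q} give $2\|\sigma\|\leq\|d'\sigma\|+\|\delta'\sigma\|\leq\sqrt2\|d''\sigma\|$. That is,
\begin{equation}\label{gap0}
\sqrt2\,\|\sigma\|\leq\|d''\sigma\| .
\end{equation}

\subsection{Regularity at the singular locus}

When $\theta>\pi$, a harmonic 1-form need not be of class $W^{1,2}$. The next lemma gives the regularity that does hold.

\begin{lm}\label{reg}
Let $\sigma\in\Omega^{2,0}$ be of class $W^{1,2}$ near a singular point, with $\Delta\sigma=0$. Then $d'\sigma$ and $\delta'\sigma$ are of class $W^{1,2}$ near that point.
\end{lm}

\begin{proof}
We start with a fact on $C_\theta$. Let $f$ be a function, or the coefficient of a 1-form $f\,dw$. Suppose that $f$ is smooth for $r>0$ and vanishes for large $r$, and that $f,\pt_{\bar w}f\in L^2$. We claim that $\|\pt f\|_{L^2}\leq C\|\pt_{\bar w}f\|_{L^2}$.

Write $f=\sum f_\nu(r)e^{i\nu\vartheta}$, where $\nu$ ranges over $\frac{2\pi}\theta\mathbb Z$ or $\frac{2\pi}\theta\mathbb Z-1$. Since $\theta<2\pi$, no $\nu$ lies in $(-1,0)$. The modes of $2\pt_{\bar w}f$ are $g_\nu=f_\nu'-\nu f_\nu/r$, and
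\[
\int_\varepsilon^\infty\Big(|f_\nu'|^2+\frac{\nu^2}{r^2}|f_\nu|^2\Big)r\,dr=\int_\varepsilon^\infty|g_\nu|^2r\,dr-\nu|f_\nu(\varepsilon)|^2 .
\]
For $\nu\geq0$ the last term has the right sign. For $\nu\leq-1$ we have $f_\nu=r^\nu\big(c+\int_0^rt^{-\nu}g_\nu\,dt\big)$, and $c=0$ because $r^\nu\notin L^2$. So $f_\nu(\varepsilon)\to0$ by the Cauchy--Schwarz inequality. This proves the claim.

The equation $\delta''d''\sigma=0$ is an elliptic system in divergence form. Its coefficients are smooth in linear coordinates, it has no term of order zero, and its principal part is $G^{ij}\pt_i\pt_j$. Rescaled interior estimates give $r\,\pt^2\sigma\in L^2$. Difference quotients in $y$ give $\pt_y\sigma\in W^{1,2}$. Since $\varphi$ is radial, $G^{ij}$ is block diagonal up to $O(r)$, with scalar block in the $w$-directions. The equation now shows that $\pt_w\pt_{\bar w}\sigma\in L^2$.

Regard $\sigma$ as a 2-form on $C_\theta\times\R^2$ and write
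\[
\sigma=f_1\,dy^1\wedge dy^2+f_2\,i\,dw\wedge d\bar w+\sum_{a=1,2}\mathrm{Re}(\alpha_a\,dw)\wedge dy^a .
\]
Apply the claim, after a cut-off and on almost every slice $y=\mathrm{const}$, to the forms $\pt_wf_j\,dw$ and to the functions $\overline{\pt_{\bar w}\alpha_a}$. It follows that $\pt f_j$ and $\pt_{\bar w}\alpha_a$ are in $W^{1,2}$.

Thus all first derivatives of $\sigma$ are in $W^{1,2}$, except possibly $\pt_w\alpha_a$ and their conjugates. The divergence and curl of $\mathrm{Re}(\alpha_a\,dw)$ on $C_\theta$ involve only $\pt_{\bar w}\alpha_a$. So the exceptional derivatives do not occur in $d'\sigma$, and they occur in $\delta'\sigma$ only with coefficients $O(r)$. Since $r\,\pt^2\sigma\in L^2$, the lemma follows.
\end{proof}

\begin{lm}\label{apriori}
Let $u=u_1+d''\sigma\in\Omega^{2,1}$, where $u_1,\sigma,d'\sigma,\delta'\sigma\in\W$ and $\Delta\sigma\in L^2$. Then
\[
\|u\|^2\leq2\big(\|d''u\|^2+\|\delta''u\|^2\big).
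\]
\end{lm}

\begin{proof}
By~\eqref{kahler}, the forms $d'u,\delta'u,d''u,\delta''u$ are in $L^2$. We first show that $Q(u,u)=0$. By~\eqref{Q} it is enough to treat $u=d''\sigma$. Applying~\eqref{Q} to $d'\sigma$ and to $\delta'\sigma$ gives
\[
\|d'u\|=\|d''d'\sigma\|=\|\delta'd'\sigma\|,\qquad \|\delta'u\|=\|d''\delta'\sigma\|=\|d'\delta'\sigma\| .
\]
The forms $\delta'd'\sigma$ and $d'\delta'\sigma$ are orthogonal, because $d'\sigma\in\W$. Their sum is $\Delta\sigma=\delta''u$. Hence $Q(u,u)=0$.

Return to a general $u$. We next show that
\begin{equation}\label{stokes}
\la u,d'\iota u\ra=\la\delta'u,\iota u\ra .
\end{equation}
The operator $\iota d''+d''\iota$ has order zero. So $\iota u$ is the sum of an element of $\W$, for which integration by parts is allowed, and of $-d''\zeta$, where $\zeta=\iota\sigma$. Both $\zeta$ and $d'\zeta=2\sigma-\iota d'\sigma$ lie in $\W$. Therefore
\[
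\la u,d'd''\zeta\ra=-\la u,d''d'\zeta\ra=-\la\delta''u,d'\zeta\ra .
\]
For $\zeta$ with compact support in $M^\circ$, equation~\eqref{kahler} gives $\la\delta'u,d''\zeta\ra=-\la\delta''u,d'\zeta\ra$, and this extends to $\zeta\in\W$ by density. This proves~\eqref{stokes}.

By~\eqref{euler} and~\eqref{stokes}, $\|u\|^2=\la\delta'u,\iota u\ra+\la u,\iota d'u\ra$. Thus $\|u\|\leq\|\delta'u\|+\|d'u\|$, and $Q(u,u)=0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thL2}]
By~\eqref{gap0}, every element of the $L^2$-closure of $d''(\Omega^{2,0}\cap\W)$ has the form $d\sigma$ with $\|\sigma\|<\infty$. Let $d\sigma$ be the orthogonal projection of $\omega$ onto this closure, and put $u=\omega-d\sigma$. Then $\delta''u=0$ and $d''u=d\omega$. By ellipticity, $\sigma$ and $u$ are smooth on $M^\circ$.

Near a singular point $u$ is closed. By Lemma~\ref{exact} it equals $d''\sigma_0$ there, with $\sigma_0\in W^{1,2}$ and $\Delta\sigma_0=0$, so Lemma~\ref{reg} applies to $\sigma_0$. For a tame cut-off function $\chi$ we have $\chi u=d''(\chi\sigma_0)-d''\chi\wedge\sigma_0$. Using a partition of unity, we see that $\chi u$ satisfies the hypotheses of Lemma~\ref{apriori} for every tame $\chi$ with compact support in $M$.

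Take $\chi_j=\chi_0(b/j)$, where $\chi_0$ has compact support and equals 1 near $0$. Then $|d\chi_j|_G\to0$ uniformly. In the limit, Lemma~\ref{apriori} gives $\|u\|^2\leq2\|d\omega\|^2$.
\end{proof}

\section{Infinitesimal rigidity}\label{sinf}

Let $M$ be as in Theorem~\ref{thInf}. A \emph{first-order deformation} consists of a cocycle $\dot\rho$ of $\pi_1M^\circ$ with values in the Killing fields, and a smooth vector field $v$ on the universal cover of $M^\circ$ that is $\dot\rho$-automorphic. This means that $v$ changes by the Killing field $\dot\rho(\gamma)$ under the deck transformation $\gamma$.

The deformation \emph{preserves the cone angles} if $\dot\rho$ is a coboundary on the group generated by each meridian. It \emph{preserves the induced metric} if $v$ is isometric along the boundary. At the singular points of $\pt M$ we ask only that the variation $\dot B$ of the shape operator be square integrable. The deformation is \emph{trivial} if $\dot\rho$ is the coboundary of a Killing field that coincides with $v$ along the boundary.

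\subsection{Construction of potentials}

\begin{lm}\label{psi}
There is a positive, radial, strictly concave function $\psi$ on $M$.
\end{lm}

\begin{proof}
In the hyperbolic case take $\psi=1$. In the AdS case let $d_\pm$ be the time distance to $\pt_\pm M$. A longest timelike curve from $\pt_-M$ to $\pt_+M$ is a geodesic orthogonal to $\pt_-M$. Since the angles are less than $2\pi$, it either is a particle or misses the particles. In both cases $\pt_-M$ has a focal point along it before time $\pi$. Hence $d_++d_-<\pi$, and $t_0:=\max_M\min(d_+,d_-)<\pi/2$.

For times $t<\pi/2$ the normal exponential map of $\pt_-M$ is a local diffeomorphism, by convexity. It is also injective. Indeed, for $t_1<\pi/2$ consider the graph of the minimum of $t_1$ and the exit time from $M$. Its image is a closed, locally achronal surface homotopic to $\pt_-M$, hence an embedded Cauchy surface, and these surfaces move to the future as $t_1$ grows. So $t=d_-$ is a tame function on $\{d_-<\pi/2\}$, and the principal curvatures $\kappa$ of its level sets satisfy $\kappa>-\tan t$.

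For a function $F(t)$, the form $D^2F$ is diagonal. Its values are $F''+F$ on $\pt_t$ and $-\kappa F'-F$ on unit principal directions. Take $F(t)=\sin(a(t+\varepsilon))$, where $a>1$, $\varepsilon>0$ and $a(t_0+2\varepsilon)<\pi/2$. On $[0,t_0+\varepsilon]$ we have $F''+F<0$, $F'>0$ and $F'\tan t<F$. So $F(d_-)$ is strictly concave on $\{d_-\leq t_0+\varepsilon\}$, and likewise for $d_+$. Extend $F$ by a constant. Then $\rmin(F(d_+),F(d_-))$ is tame and strictly concave on $M$, and we make it radial.
\end{proof}

We shall use the following construction twice. Let $\varrho$ be a positive 1-homogeneous function, defined on the inner side of the boundary and tending to 0 there. Assume that $G_\psi+G_\varrho>0$ near the boundary. Let $\Theta$ be a smooth convex function with $\Theta(t)=0$ for $t\leq0$ and $\Theta(t)=t-1$ for $t\geq2$. For large $A$ put
\begin{equation}\label{pot}
b=\Theta\big(\log(\psi/\varrho)-A\big),\qquad \varphi=-\log\psi+b/2 .
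\end{equation}
The Hessian of $\varphi$ is at least $(1-\Theta')G_\psi+\frac12\Theta'(G_\psi+G_\varrho)$, so it is positive definite. It equals $\frac12(G_\psi+G_\varrho)$ close to the boundary. It equals $G_\psi$ outside a neighborhood of the boundary, which shrinks as $A\to\infty$.

To estimate norms, let $*\kappa$ be the bivector dual to a 2-covector $\kappa$ under $dx$. Then
\begin{equation}\label{star}
|\kappa|_G^2\det G=|{*\kappa}|_G^2 ,
\end{equation}
and $*(X\wedge Y)$ lies in the plane $\ker X\cap\ker Y$.

\subsection{Smooth boundaries}

\begin{proof}[Proof of Theorem~\ref{thInf}]
Let $\varrho$ be a tame defining function of $\pt M$. Work in an affine slice of $\hat M$, and write a vector at $x$ as $ax+\xi$ with $\xi$ tangent to the slice. Near the boundary we have $G_\varrho=d\varrho^2/\varrho^2-D^2\varrho/\varrho$ and $-D^2\varrho(\xi,\xi)\geq c|\xi|^2-C\,d\varrho(\xi)^2$. Also $G_\psi\asymp a^2+|\xi|^2$. Hence, for small $\varrho$,
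\begin{equation}\label{asym}
G_\psi+G_\varrho\asymp a^2+\frac{|\xi|^2}{\varrho}+\frac{d\varrho(\xi)^2}{\varrho^2}.
\end{equation}
Define $\varphi$ by~\eqref{pot}, and make it radial while changing its Hessian by a factor at most 2. By~\eqref{asym}, $|db|_G$ is bounded. So $\varphi$ is a complete potential on the interior of $M$. If $\pt M=\emptyset$, take $\varphi=-\log\psi$.

For a regular point $p$ of the lifted boundary, let $K(p)$ be the unique Killing field that agrees with $v$ at $p$ to first order along the boundary. The section $K$ is $\dot\rho$-automorphic. Differentiating the structure equations of the surface, in which only $B$ varies, gives
\[
dK(\xi)=\pm\,\mathsf n^\flat\wedge(\dot B\xi)^\flat ,
\]
where $\mathsf n$ is the unit normal. Extend $K$ to a collar of $\pt M$ by making it constant along a transverse line field, which near the singular points we take parallel to the singular line. Near any singular point there is also a constant automorphic section, because the cone angles are preserved. In the collar it differs from $K$ by a section of class $W^{1,2}$. A partition of unity therefore extends $K$ from a smaller collar to an automorphic section over the whole universal cover of $M^\circ$, such that the closed form $\omega=dK$ is locally square integrable in the interior of $M$.

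We claim that $\|\omega\|<\infty$. Let $x$ be a point of the collar over $p\in\pt M$, so that $|x-p|=O(\varrho)$. The bivector dual to $\mathsf n^\flat\wedge(\dot B\xi)^\flat$ is $p\wedge\xi'$, with $\xi'$ tangent to the boundary at $p$ and $|\xi'|\leq C|\dot B||\xi|$. By~\eqref{asym}, at $x$ we have $|p|_G^2=O(1)$ and $|\xi'|_G^2=O(|\xi'|^2/\varrho)$. Moreover, a bounded covector on $M$ has squared $G$-norm $O(\varrho)$. Now~\eqref{star} gives $|\omega|_G^2\det G\leq C|\dot B(p)|^2$, which is integrable.

By Theorem~\ref{thL2}, $\omega=d\sigma$ for an invariant section $\sigma$ with $\|\sigma\|<\infty$. So $K-\sigma$ is a constant Killing field, and $\dot\rho$ is its coboundary. The section $\sigma$ is constant along the lines of the collar. By~\eqref{asym}, every fixed nonzero bivector has squared $G$-norm at least $c/\varrho$, which is not integrable along such a line. Hence $\sigma=0$ in the collar. So $v$ coincides with the Killing field $K-\sigma$ along the boundary.
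\end{proof}

\subsection{Convex cores}

\begin{prop}\label{core}
If $N_0\in\G^*$ is a limit of rational spacetimes $N_j$, then $L_+\cap L_-=0$ at $N_0$.
\end{prop}

\begin{proof}
\emph{Step 1: a common model.} The core $C_0$ of $N_0$ lies in the interior of a compact $M\subset N_0$ with strictly convex boundary. Let $\psi$ be given by Lemma~\ref{psi}. By the Ehresmann--Thurston principle, for large $j$ the manifold $M$ carries an AdS metric $g_j$ with the holonomy of $N_j$. We may assume that $g_j=g_0$ near the particles and that $g_j\to g_0$ smoothly. For large $j$, $\pt M$ is strictly convex and $\psi$ is strictly concave for $g_j$. Thus $(M,g_j)$ embeds in $N_j$ and contains its core $C_j$.

The surfaces $\pt_\pm C_j$ are uniformly Lipschitz graphs. Any limit of the $C_j$ is a nonempty closed convex set, so it contains $C_0$. Fix a slab $U=S\times[0,2]$ in the interior of $C_0$, in which the particles are vertical. Then $U$ lies in the interior of $C_j$ for large $j$.

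\emph{Step 2: a potential.} Each face of $\pt C_j$ lies in the zero set of a linear function $X$, which is positive inside $C_j$ and radial near the particles. The edges are finitely many disjoint closed geodesics. Put $\varrho=X$ near the faces, and $\varrho=\rmin(X,Y)$ near an edge between the faces $\{X=0\}$ and $\{Y=0\}$.

This function is concave, so $G_\varrho\geq d\varrho^2/\varrho^2$. Hence~\eqref{pot} defines a complete potential on the interior of $C_j$, with $G\geq G_\psi/2$. Choose $A=A_j$ so large that $G=G_\psi$ on $U$.

\emph{Step 3: forms of finite norm.} We show that each $u^+\in PL_+(N_j)$ is represented by a closed form $\omega_+$ that vanishes near the particles and has finite norm near $\pt_+C_j$.

Write $Pu^+=(dE_{l_+}v,dE_{-l_+}v)$. Represent $v$ by a variation of $m_+$ that is trivial near the cone points and that only rescales the longitudinal coordinate $z$ in a collar of each edge. Bend with the fixed weights of $l_+$. This represents $Pu^+$ by a closed form on $\pt_+C_j$ with three properties. It vanishes near the particles. On each face it takes values in the stabilizer of the plane of that face. Near each edge it is a constant multiple of $dz\otimes(\text{unit translation along the edge})$.

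Apply $P$ (see Section~\ref{scoh}) and extend the result to the inner side of $\pt_+C_j$. Near the edges use the same formula, with $z$ given by orthogonal projection to the edge. Elsewhere pull back by orthogonal projection to the faces. We obtain a smooth bounded closed form. Where $\varrho=X$, it takes values in $X\wedge E^*$. Near an edge it is a multiple of $dz\otimes X\wedge Y$.

In both cases the bivectors dual to its values lie in subspaces on which $G_\varrho$ vanishes. By~\eqref{star} and the bound $G\geq G_\psi/2$, the density $|\omega_+|^2_G\det G$ is bounded. We extend $\omega_+$ to a closed form on all of $C_j$, vanishing near the particles. In the same way each $u^-\in PL_-(N_j)$ has a representative $\omega_-$ of finite norm near $\pt_-C_j$.

\emph{Step 4: a uniform estimate.} Below, $C$ denotes constants independent of $j$. They exist because the flat bundles and the forms $G=G_\psi$ converge on $U$.

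Represent $u^+-u^-$ by a form $\eta$ with compact support in $S^\circ$ and with $|\eta|\leq C|u^+-u^-|$, and pull it back to $U$. On $U$ we have $\omega_+-\omega_-=\eta+d\sigma_1$, where $\sigma_1$ is parallel near the particles. Let $\chi$ be a fixed function of the second coordinate of $U$, equal to 0 near 0 and to 1 on $[1,2]$. Define
\[
\omega=\omega_-+\chi\eta+d(\chi\sigma_1)\quad\text{on }U,
\]
and put $\omega=\omega_+$ above $U$ and $\omega=\omega_-$ below $U$. Then $\|\omega\|<\infty$ and $d\omega=d\chi\wedge\eta$. Theorem~\ref{thL2} gives $\sigma$ with $\|\omega-d\sigma\|\leq C|u^+-u^-|$.

On $S^\circ\times[1,2]$ the form $\omega-d\sigma$ is closed and represents $u^+$. By Poincar\'e duality, the $L^2$ norm of a closed form there controls its class. Thus
\[
|u^+|\leq C|u^+-u^-|\qquad\text{for all } u^\pm\in PL_\pm(N_j).
\]
Letting $j\to\infty$ gives $PL_+\cap PL_-=0$ at $N_0$.
\end{proof}

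\section{Global rigidity}

\subsection{Two length estimates}

Let $\mathcal A$ be the common area of the metrics in $\T$.

\begin{lm}\label{length}
Let $N$ be rational, and put $i_0=i(l_+,l_-)$. Then the following hold, also with the signs exchanged.
\begin{enumerate}
\item[(i)] $i(\gamma,l_-)\leq\ell_\gamma(m_+)$ for every simple closed curve $\gamma$.
\item[(ii)] $\ell_{l_+}(m_+)\leq\sqrt{3\mathcal A\,i_0}+2i_0$.
\end{enumerate}
\end{lm}

\begin{proof}
In the coordinates~\eqref{cosmo} put $s=\sin\tau$ and $c=\cos\tau$. These functions are positive and $C^{1,1}$, and $s$ is linear near the particles. Almost everywhere
\[
\Hess s=s\,(g-d\beta^2),\qquad \Hess c=c\,(g-m).
\]
Restrict $s$ to $\pt_+C$. At an edge of weight $a$, consider the two unit vectors that are normal to the edge and point into the adjacent faces. Their sum is $-2\sinh(a/2)\,\nu$, where $\nu$ is a future unit vector. Since $ds(\nu)\geq c$, the derivatives of $s$ in these two directions add up to at most $-ac$.

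(i) Along the $m_+$-geodesic $\gamma$ it follows that $s''\leq s(1-\beta'^2)$ as distributions. Divide by $s$ and integrate. Since $\int s''/s=\int(s'/s)^2\geq0$, we get $\int\beta'^2\leq\ell_\gamma(m_+)$. Hence $i(\gamma,l_-)\leq\int|\beta'|\leq\ell_\gamma(m_+)$.

(ii) Let $dl$ be the measure on $\pt_+C$ given by length along the edges, multiplied by their weights. Its mass is $\ell_{l_+}(m_+)$. The Laplacian of $s$ on $\pt_+C$ is at most $2s\,d\mathrm{area}-c\,dl$. Dividing by $s$ and integrating as before gives
\begin{equation}\label{l1}
\int\frac cs\,dl\leq2\mathcal A .
\end{equation}

Now let $\gamma$ be an edge, that is, a closed spacelike geodesic of $N$. Along it $s''=s(1-\beta'^2)$ and $c''\leq c$. A positive periodic function with $f''\leq f$ satisfies $|f'|\leq f$, since otherwise $f'/f$ would blow up in finite time. Thus $|\tau'|\leq\min(\tan\tau,\cot\tau)\leq1$, and~\eqref{cosmo} gives $s|\beta'|\leq\sqrt2$.

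In the universal cover of $N^\circ$, each wall separates and lies in the zero set of a linear function. Such a function satisfies $f''=f$ along a lift of $\gamma$, so the lift crosses each wall at most once. Hence $\int_\gamma|\beta'|\leq i(\gamma,l_-)$. Since $\int_\gamma s=\int_\gamma s\beta'^2$, we obtain
\begin{equation}\label{l2}
\int s\,dl\leq\sqrt2\,i_0 .
\end{equation}
Finally, $1\leq\sqrt c+s$ and $\sqrt c=\sqrt{c/s}\,\sqrt s$. So (ii) follows from~\eqref{l1}, \eqref{l2} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Bending laminations}

For $\lambda,\mu\neq0$ put $\Phi_t=E_{2t\mu}\circ E_{2t\lambda}$. By~\eqref{mess} and (E4), the map $N\mapsto h_r$ is a bijection from $\B^{-1}(t\lambda,t\mu)$ to the set of fixed points of $\Phi_t$. The condition $L_+\cap L_-=0$ says that 1 is not an eigenvalue of $d\Phi_t$ at the fixed point. In that case we call $N$ \emph{nondegenerate}. We identify $\T$ with $\R^{6k-6+2n}$ by a diffeomorphism.

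\begin{lm}\label{degree}
Let $\lambda,\mu$ fill. Assume that Lemma~\ref{length}(ii) holds, with both signs, on $\B^{-1}(t\lambda,t\mu)$ for all $t\in(0,1]$. Then the zeros of $\Phi_1-\id$ form a compact set of total index 1.
\end{lm}

\begin{proof}
At a fixed point $h_r$ of $\Phi_t$ we have $\ell_\lambda(h_r)=\ell_\lambda(m_+)$ and $\ell_\mu(h_r)=\ell_\mu(m_-)$. Dividing (ii) by $t$ bounds $\ell_\lambda+\ell_\mu$ at $h_r$ independently of $t$. By (E3), the zeros of $(\Phi_t-\id)/t$ for $t\in(0,1]$ lie in one compact set.

This family extends continuously to $t=0$ by $2(e_\lambda+e_\mu)$, a Hamiltonian vector field of $\ell_\lambda+\ell_\mu$. That function is proper, and strictly convex along earthquake paths. By (E4), its only critical point is its minimum. So the vector field has a single zero, of index 1. Homotopy invariance of the degree concludes.
\end{proof}

\begin{prop}\label{all}
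Every $N\in\G^*$ is nondegenerate, the map $\B$ is a local homeomorphism, and rational spacetimes are dense in $\G^*$.
\end{prop}

\begin{proof}
Let $\mathscr U$ be the closure in $\G^*$ of the set of rational spacetimes. It is nonempty, by Lemmas~\ref{length} and~\ref{degree} applied to a filling pair of multicurves. Each $N\in\mathscr U$ is nondegenerate by Proposition~\ref{core}.

By (E1) and the implicit function theorem with a continuous parameter, every pair close to $\B(N)$ is realized by a unique spacetime close to $N$, and this spacetime depends continuously on the pair. So $\B$ is a local homeomorphism at $N$. Pairs of multicurves are dense, so a neighborhood of $N$ lies in $\mathscr U$. Since $\G^*$ is connected, $\mathscr U=\G^*$.
\end{proof}

By density, Lemma~\ref{length} now holds on all of $\G$.

\begin{proof}[Proof of Theorem~\ref{thB} and Corollary~\ref{crE}]
Let $(\lambda,\mu)=\B(N)$, and suppose that $i(\alpha,\lambda)=i(\alpha,\mu)=0$ for some $\alpha\neq0$. By (E1) and (E2), the flow of $e_\alpha$ commutes with $\Phi_1$. By (E4), $e_\alpha$ does not vanish. So the fixed point $h_r$ is not isolated, which contradicts Proposition~\ref{all}. Hence $\lambda$ and $\mu$ fill.

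The function $N\mapsto\det\big(d_{h_r}(E_{2l_-}\circ E_{2l_+})-\id\big)$ is continuous and has no zero on the connected set $\G^*$. So all fixed points, for all filling pairs, have the same index $\pm1$. By Lemma~\ref{degree}, each filling pair has exactly one fixed point. Thus $\B$ is a bijective local homeomorphism onto the set of filling pairs.
\end{proof}

\subsection{Varying the lamination}

To prove Theorem~\ref{thI}, we need to recognize $PL_\pm$ as the directions in which $m_\pm$ is constant.

\begin{lm}\label{bracket}
For $h$ in a compact subset of $\T$ and all $\lambda,\lambda'\in\ML$,
\[
\big|[e_\lambda,e_{\lambda'}](h)\big|\leq C\,|e_{\lambda'}(h)-e_\lambda(h)|^2 .
\]
\end{lm}

\begin{proof}
By (E1) we may assume that $\lambda,\lambda'$ are distinct simple closed geodesics with weights $a,a'$. By (E2), the bracket is up to sign the Hamiltonian vector field of $aa'\sum\cos\alpha_p$.

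The differentials $d\alpha_p$ are uniformly bounded. Indeed, represent a unit tangent vector to $\T$ by a bounded smooth variation of $h$, supported away from the cone points. The normal displacement $f$ of a closed geodesic solves $f''-f=O(1)$, so $f$ and $f'$ are bounded. The variation of $\alpha_p$ is the difference of the two values of $f'$, up to $O(1)$. It therefore suffices to prove
\begin{equation}\label{sin}
aa'\sum_p\sin\alpha_p\leq C|v|^2,\qquad v=e_{\lambda'}(h)-e_\lambda(h).
\end{equation}

Identify $\mathfrak{sl}_2\R$ with $\R^{2,1}=\R x\oplus TS^\circ$, where $x$ is the position vector. Closed 1-forms with values in $TS^\circ$ are exactly the symmetric Codazzi tensors. The vector $v$ is represented by a compactly supported Codazzi tensor $\eta$ with $|\eta|\leq C|v|$: take a closed representative bounded in $C^1$ by $C|v|$, and remove its $x$-component by adding the differential of a vector field.

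Any other compactly supported Codazzi representative has the form $T=\eta+f\,\id-\Hess f$, where $f$ is linear near the cone points. The cofactor tensor of $\eta$ is divergence free, and $\int\det\Hess f=-\frac12\int|df|^2$ by Bochner's formula. So
\begin{equation}\label{det}
\int\det T=\int\Big(\det\eta+f\tr\eta+f^2+\tfrac12|df|^2\Big)\geq-C|v|^2 .
\end{equation}

Let $r$ be the signed distance to $\lambda$ in a collar. Let $F_\varepsilon(r)$ be the smoothing of $a\max(\sinh r,0)$ on $|r|\leq\varepsilon$, and put $T_\varepsilon=\Hess F_\varepsilon-F_\varepsilon\,\id$, extended by zero. This Codazzi tensor represents $e_\lambda(h)$. Its normal eigenvalue is $O(1/\varepsilon)$ and tends to $a$ times the Dirac mass on $\lambda$. Its tangential eigenvalue is $O(\varepsilon)$. Hence $\int\det T_\varepsilon\to0$.

Define $T'_\varepsilon$ in the same way from $\lambda'$. A crossing contributes $aa'\sin^2\alpha_p/\sin\alpha_p$ to the limit of the mixed term. Therefore $\int\det(T'_\varepsilon-T_\varepsilon)\to-aa'\sum\sin\alpha_p$. Now~\eqref{det} gives~\eqref{sin}.
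\end{proof}

\begin{lm}\label{vary}
Let $m_j\to m$ in $\T$, and let $\lambda_j,\lambda'_j\to\lambda$ in $\ML$. Put $v_j=(e_{\lambda'_j}-e_{\lambda_j})(m_j)$. Then
\[
E_{\pm\lambda'_j}m_j-E_{\pm\lambda_j}m_j=\pm\,d_mE_{\pm\lambda}(v_j)+o(|v_j|).
\]
\end{lm}

\begin{proof}
Let $V=e_{\lambda_j'}-e_{\lambda_j}$, and put $Y(t)=(dE_{t\lambda'_j})^{-1}V(E_{t\lambda'_j}m_j)$ for $|t|\leq1$. The derivative $Y'$ is the pull-back of $[e_{\lambda'_j},V]$. So $|Y'|\leq C|Y|^2$ by Lemma~\ref{bracket}, and $Y(t)=v_j+O(|v_j|^2)$.

The curve $t\mapsto E_{-t\lambda_j}E_{t\lambda'_j}m_j$ has velocity $dE_{-t\lambda_j}\,dE_{t\lambda'_j}Y(t)$, which is $v_j+o(|v_j|)$ by (E1). Hence $E_{\pm\lambda'_j}m_j=E_{\pm\lambda_j}\big(m_j\pm v_j+o(|v_j|)\big)$, and the lemma follows.
\end{proof}

\subsection{Induced metrics}

\begin{proof}[Proof of Theorem~\ref{thI}]
The map $\I$ is continuous. It is proper: by Lemma~\ref{length}(i), a bound on $m_+$ bounds $l_-$, and $(m_-,l_-)$ is a global coordinate on $\G$.

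It maps the Fuchsian locus bijectively onto the diagonal of $\T\times\T$. If $N\in\G^*$, then $i(l_+,l_-)>0$ by Theorem~\ref{thB}. Strict convexity of $\ell_{l_+}$ along the earthquake path from $h_l$ through $m_-$ to $h_r$ gives
\[
\ell_{l_+}(m_-)<\tfrac12\big(\ell_{l_+}(h_l)+\ell_{l_+}(h_r)\big)=\ell_{l_+}(m_+).
\]
So $\I$ maps $\G^*$ properly into the complement of the diagonal.

We claim that $\I$ is locally injective on $\G^*$. Otherwise there are spacetimes $N_j\neq N'_j$, both converging to some $N\in\G^*$, with $\I(N_j)=\I(N'_j)$. After passing to a subsequence, the normalized difference of their parameters $(h_l,h_r)$ converges to a unit vector $u$. By~\eqref{mess} and Lemma~\ref{vary} applied to the future boundaries, $u\in PL_+$. The past boundaries give $u\in PL_-$ in the same way. This contradicts Proposition~\ref{all}.

By invariance of domain, $\I|_{\G^*}$ is a proper local homeomorphism, hence a covering of the complement of the diagonal. That complement is simply connected, because the diagonal has codimension $6k-6+2n\geq3$, and $\G^*$ is connected. So $\I$ is a proper continuous bijection $\G\to\T\times\T$, that is, a homeomorphism.
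\end{proof}

\end{document}
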